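\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{problem}[equation]{Problem}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\MO}[1]{MO\langle #1\rangle}
\newcommand{\BO}[1]{BO\langle #1\rangle}
\newcommand{\BPb}{\overline{BP}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Boundaries of highly connected manifolds]{Exotic spheres that bound manifolds of connectivity one third of their dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the first stem in which an element outside the image of $J$ dies in the Thom spectrum $\MO{n}$. This stem is at most $3n+15$ for infinitely many $n$, and it is always at least $3n-O(\log n)$. At a prime $p$, the lower limit of its ratio to $n$ is $p+1$. This answers a question and proves a conjecture of Burklund, Hahn, and Senger. The $2$-primary elements are products of Mahowald's $\eta_j$ with the image of $J$, which we detect by means of the Chow degree.
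\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This manuscript concerns the kernel of the unit map $\pi_*S\to\pi_*\MO{n}$. Theorem~\ref{thm:main} determines how early this kernel can exceed the image of $J$. Along the way, Theorem~\ref{thm:elements} produces infinite families of elements in the kernel, and Theorem~\ref{thm:line} shows that they occur about as early as possible.

\subsection{Boundaries of highly connected manifolds}

Let $\MO{n}$ be the Thom spectrum of the $(n-1)$-connected cover $\BO{n}$, where $n\geq3$. Let $\kappa(n)$ be the least $k$ such that the kernel of $\pi_kS\to\pi_k\MO{n}$ contains an element outside the image of $J$. Let $\kappa_p(n)$ be its $p$-local analogue. In dimensions $k<\kappa(n)$, a homotopy $k$-sphere that bounds an $(n-1)$-connected manifold also bounds a parallelizable manifold \cite[Satz 1.7]{Stolz}.

Burklund, Hahn, and Senger, who write $\alpha(n)$ for $\kappa(n)$, proved that $\kappa(n)\geq\frac{12}{5}n-o(n)$ \cite{BHS2}. They conjectured that $\frac{12}{5}$ can be replaced by $3$, and they posed the open problem of showing that no larger number works. Their Question 2.5 asks whether $\kappa(n)/n$ tends to $3$ along some sequence. It also notes that no estimate of the upper limit is known, and it conjectures that $\liminf\kappa_p(n)/n=|v_2|/|v_1|$.

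\begin{thm}\label{thm:main}
\leavevmode
\begin{enumerate}
\item If $n=2^j-8$ with $j\geq4$, then $\kappa_2(n)\leq3n+15$. For all $n$, $\kappa_2(n)\leq5n+34$.
\item If $p$ is odd and $n=(2p-2)p^j$ with $j\geq1$, then $\kappa_p(n)\leq(p+1)n-3$.
\item For each $p$, $\kappa_p(n)\geq(p+1)n-O(\log n)$. Also $\kappa(n)\geq3n-O(\log n)$.
\end{enumerate}
Consequently $\liminf\kappa_p(n)/n=p+1$ for every prime $p$, and
\[
\liminf\kappa(n)/n=3,\qquad\limsup\kappa(n)/n\leq5.
\]
\end{thm}

\begin{cor}\label{cor:manifolds}
Let $n=2^j-8$ with $j\geq4$. There is a homotopy sphere of dimension $3n+15$ that bounds an $(n-1)$-connected manifold but does not bound a parallelizable manifold.
\end{cor}

\subsection{Some elements of the kernel}

The main new content of Theorem~\ref{thm:main} lies in parts (1) and (2). Write $\rho_{8i-1}$ for a generator of the $2$-primary image of $J$ in stem $8i-1$. Write $\eta_j$ for any element of $\pi_{2^j}S$ that is detected by $h_1h_j$ \cite{Mah77}.

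\begin{thm}\label{thm:elements}
Each row of the table describes an element of Adams--Novikov filtration exactly $3$. It is not in the image of $J$, and it maps to zero in $\pi_*\MO{n}$.
\[
\begin{array}{lllll}
\toprule
\text{prime}&\text{element}&\text{stem}&n&\text{condition}\\
\midrule
2&\eta_j\,\rho_{8i-1}&2^j+8i-1&8i&1\leq i<2^{j-4}\\
\text{odd}&\text{detected by }\alpha_1\beta_{p^j}&(p+1)n-3&(2p-2)p^j&j\geq1\\
\bottomrule
\end{array}
\]
\end{thm}

In the first row, it is evident that the product dies in $\MO{n}$, and the work is to show that it is non-zero. In the second row, the work is to construct a representative that dies.

\subsection{A line of slope $\frac16$}

Stolz observed that the elements of the kernel have large Adams filtration. So part (3) of Theorem~\ref{thm:main} requires an upper bound for the Adams filtration of the cokernel of $J$. At odd primes, the bound that we need is a theorem of Burklund. At the prime $2$, it is \cite[Conjecture 1.9]{BHS2}, which we prove.

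\begin{thm}\label{thm:line}
Let $p=2$. There is a constant $c$ such that, for all $k>0$, every non-zero element in the kernel of $\pi_kS\to\pi_kL_{K(1)}S$ has Adams filtration at most $\frac k6+c$.
\end{thm}

The earlier bounds are $\frac3{10}k+O(\log k)$, due to Davis and Mahowald \cite{DM89}, and $\frac14k+o(k)$, due to Burklund \cite[Appendix B]{BHS1}.

\subsection{The Chow degree}

Our method comes from Isaksen, Kong, Li, Ruan, and Zhu \cite{IKLRZ}, who use it to study $w_1$-periodic motivic families that include the $\eta_j$. They sort classes by Chow degree. Chow degree zero is a doubled copy of classical $\mathrm{Ext}$, and the next layer is assembled from multiples of certain classes $q_i$, as in \cite{BX}. A class is then shown to be non-zero by observing that very little lies beneath it in Chow degree.

We apply this idea in the Adams--Novikov cobar complex, where the Chow degree counts factors of $q_i$. Our products have large Chow degree. However, two contractions move them to cohomological degree one, and there only powers of $q_1$ lie beneath them. The towers in \cite{IKLRZ}, whose lengths are governed by a $2$-adic valuation, have counterparts in the proof of Theorem~\ref{thm:line}.

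\subsection{Relationship to earlier work}

Low-dimensional cases of the products $\eta_j\rho_{8i-1}$ are visible in \cite{IWX}. The non-vanishing of $\alpha_1\beta_{p^j}$ is due to Miller, Ravenel, and Wilson \cite{MRW}; we include a short proof by Chow degree. Our representative for it uses the map $b$ of Devinatz, Hopkins, and Smith \cite{DHS}. The contractions come from the central automorphisms of formal groups, which Burklund used to bound torsion exponents \cite{Bur}.

The differentials in Section~\ref{sec:algebra} are $2$-primary versions of those found by Miller \cite{Mil} and Andrews \cite{And} at odd primes. The use of the nilpotence theorem to bound Adams filtrations is due to Burklund \cite[Appendix B]{BHS1}.

\subsection{Future directions}

Our results leave two natural questions open.

\begin{problem}
Determine $\limsup\kappa(n)/n$. We show only that it lies between $3$ and $5$.
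\end{problem}

\begin{problem}
Find an explicit constant in Theorem~\ref{thm:line}. Ours depends on the nilpotence theorem.
\end{problem}

\subsection{Outline}

Section~\ref{sec:background} fixes notation. Section~\ref{sec:products} establishes non-zero products in the Adams--Novikov $E_2$-page. Section~\ref{sec:kernel} proves Theorems~\ref{thm:main} and~\ref{thm:elements}, assuming Theorem~\ref{thm:line} for the lower bound. That theorem is deferred because it is more technical. Section~\ref{sec:algebra} contains its algebraic input, and Section~\ref{sec:line} contains its proof.

\section{Background}\label{sec:background}

Spectra are $p$-local unless we say otherwise. We use the following conventions.
\begin{itemize}
\item $\ord$ is the $p$-adic valuation.
\item An element of internal degree $(2p-2)w$ has \emph{weight} $w$.
\item $\Omega(M)$ is the normalized cobar complex of a $BP_*BP$-comodule $M$, and $H^*(M)$ is its cohomology.
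\item $I=(p,v_1,v_2,\ldots)$, and $I_n=(p,v_1,\ldots,v_{n-1})$.
\end{itemize}
We refer to \cite{Rav} for standard facts about $BP$.

Filter $\Omega(BP_*)$ by powers of $I$. The associated graded object is the cobar complex $\Omega(P;Q)$, where $P=\F_p[t_1,t_2,\ldots]$ and $Q=\F_p[q_0,q_1,\ldots]$. The coaction is
\begin{equation}\label{eq:coaction}
q_n\mapsto\sum_{i\leq n}q_i\,t_{n-i}^{p^i},\qquad t_0=1.
\end{equation}
The \emph{Chow degree} is the degree in the variables $q_i$. The \emph{leading term} of a cochain is its component of least Chow degree. At $p=2$, this agrees with the grading of \cite{IKLRZ}, and $P$ is the double of the dual Steenrod algebra.

\begin{lem}\label{lem:coinduced}
There is an isomorphism of $P$-comodule algebras
\[
q_n^{-1}Q/(q_0,\ldots,q_{n-1})\cong\F_p[q_n^{\pm1}]\otimes\F_p[t_1^{p^n},t_2^{p^n},\ldots].
\]
In particular, the primitives are $\F_p[q_n^{\pm1}]$.
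\end{lem}

\begin{proof}
Send $q_{n+i}/q_n$ to $t_i^{p^n}$, and compare \eqref{eq:coaction} with the coproduct of $P$.
\end{proof}

Let $w>0$, and assume that $4\mid w$ if $p=2$. The image of $J$ in stem $(2p-2)w-1$ maps isomorphically onto the weight $w$ part of $H^1(BP_*)$. This group is cyclic of order $p^{\ord w+1}$ if $p$ is odd, and of order $2^{\ord w+2}$ if $p=2$. No Adams--Novikov differential hits filtration $3$, by sparseness and because $H^0(BP_*)=\Z_{(p)}$.

The stable map $J\colon\Sigma^\infty O\langle n-1\rangle\to S$ becomes null in $\MO{n}$; see \cite{Stolz,BHS1}. In particular, the image of $J$ dies in $\MO{n}$ in stems at least $n-1$.

\section{Some non-zero products in the Adams--Novikov $E_2$-page}\label{sec:products}

\subsection{The prime $2$}

We first construct the contractions.

\begin{lem}\label{lem:contract}
Let $p=2$. There are derivations $\iota_3$ and $\iota_5$ of $\Omega(BP_*/2)$ that lower cohomological degree by one, preserve weight, and commute with $d$, such that:
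\begin{enumerate}
\item $\iota_3$ raises Chow degree by at least $1$. For $M\geq2$, it takes a cochain with leading term $[t_1|t_1^M]$ to one with leading term $q_1[t_1^M]$.
\item $\iota_5$ raises Chow degree by at least $3$.
\item If $4\mid w$, then $\iota_5$ takes the reduction of a generator of $H^1(BP_*)$ in weight $w$ to $v_1^w$.
\end{enumerate}
\end{lem}

\begin{proof}
An $s$-cochain is a natural function on strings of $s$ composable strict isomorphisms $\sum^Ft_ix^{2^i}$ between $2$-typical formal group laws over $\F_2$-algebras. For odd $a$, the series $[a](x)$ is a strict automorphism that commutes with all isomorphisms. Define $\iota_ac$ on a string of length $s-1$ by inserting $[a]$ in each of the $s$ possible places and adding the values of $c$. This is the chain homotopy associated to a natural transformation from the identity functor to itself, so it commutes with $d$. It is a derivation by the formula for the cup product.

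We have $[3](x)=x+_F\sum^Fv_ix^{2^i}$, so $t_i=v_i$ on $[3]$. This gives (1). We have $[5](x)=x+_F\sum^F_{i,j}v_jv_i^{2^j}x^{2^{i+j}}$, so $t_i\in I^3$ on $[5]$. This gives (2).

For (3), write the generator as $2^{-e-2}df$, where $e=\ord w$ and $f\in BP_*$. Then $f$ is non-zero and primitive modulo $2$, so $f\equiv v_1^w$. The strict isomorphism $[5](x/5)$ is an integral lift of $[5]$, and $df$ takes the value $(5^{-w}-1)f$ on it. Finally, $\ord(5^{-w}-1)=e+2$.
\end{proof}

\begin{lem}\label{lem:leading}
Let $N$ be a power of $2$, and let $a<N$. A cocycle in $\Omega^1(BP_*/2)$ with leading term $q_1^a[t_1^{2N}]$ is not a coboundary.
\end{lem}

\begin{proof}
Suppose that the cocycle equals $df$. Since $v_1$ is primitive, we may assume that $f$ contains no power of $v_1$ as a term. By Lemma~\ref{lem:coinduced}, the leading term $f_0$ of $f$ is not primitive. Hence $df_0=q_1^a[t_1^{2N}]$ in $\Omega(P;Q/q_0)$. We also have $d(q_2^N)=q_1^N[t_1^{2N}]$, so $q_2^N+q_1^{N-a}f_0$ is primitive. This contradicts Lemma~\ref{lem:coinduced}.
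\end{proof}

\begin{prop}\label{prop:two}
Let $N$ be a power of $2$, and let $w$ be a multiple of $4$ with $0<w<N$. Let $\bar\rho$ generate $H^1(BP_*)$ in weight $w$. Let $\bar\eta\in H^2(BP_*)$ be any class with leading term $[t_1|t_1^{2N}]$. Then $\bar\rho\,\bar\eta\neq0$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:contract}, in $H^1(BP_*/2)$ we have
\[
\iota_3\iota_5(\bar\rho\,\bar\eta)=v_1^w\cdot\iota_3\bar\eta+\iota_3\bar\rho\cdot\iota_5\bar\eta+\bar\rho\cdot\iota_3\iota_5\bar\eta.
\]
The first term has leading term $q_1^{w+1}[t_1^{2N}]$. The classes $\iota_3\bar\rho$ and $\iota_3\iota_5\bar\eta$ lie in $H^0(BP_*/2)=\F_2[v_1]$, so they are multiples of $v_1^w$ and $v_1^{2N+1}$ respectively. The other two terms therefore have Chow degrees at least $w+3$ and $2N+1$. Since $w+1<N$, Lemma~\ref{lem:leading} applies to the sum.
\end{proof}

\subsection{Odd primes}

In this subsection, $p$ is odd and $N=p^j$ with $j\geq1$.

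\begin{lem}\label{lem:H0}
The group $H^0(BP_*/(p,v_1^\infty))$ is zero in weights $(p+1)N$ and $(p+1)N+1$.
\end{lem}

\begin{proof}
The leading term of a non-zero element is a primitive $f/q_1^i$ of $Q/(q_0,q_1^\infty)$, where $i\geq1$ and $f\notin(q_1)$. By Lemma~\ref{lem:coinduced}, we may assume that $f\equiv q_2^s$ modulo $q_1$. Comparing weights, we find that $s=N+d$ with $d\geq1$, and that $i$ equals $(p+1)d$ or $(p+1)d-1$.

If $i>s$, then $f/q_1^i$ has negative Chow degree. Its coboundary lies in $\Omega(P;Q/q_0)$, which is zero in negative Chow degrees. So $f/q_1^i$ is primitive in $q_1^{-1}Q/q_0$, contrary to Lemma~\ref{lem:coinduced}. Thus $i\leq s$. It follows that $d<N$, so $m=\ord s$ equals $\ord d$, and $i\geq(p+1)p^m-1$.

Now specialize to $\F_p[\mu]$ by setting $q_1=\mu^{p(p-1)}$, $q_2=-1$, $q_n=0$ for $n\geq3$, and $t_n=\mu$ for $n\geq1$. The coaction \eqref{eq:coaction} takes $q_2$ to $\mu^{p^2}-1$, and it takes $q_n$ to zero for $n\geq3$. By homogeneity, $q_2^s$ is the only term of $f$ that involves only $q_1$ and $q_2$. Hence $\mu^{p(p-1)i}$ divides $(\mu^{p^2}-1)^s-(-1)^s$. This forces $(p-1)i\leq p^{m+1}$, which contradicts the previous paragraph.
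\end{proof}

Let $\delta_0$ and $\delta_1$ be the connecting homomorphisms for $p$ and $v_1$. Let $\bar\alpha$ be the generator $p^{-j-1}d(v_1^N)$ of $H^1(BP_*)$ in weight $N$.

\begin{prop}\label{prop:odd}
The product $\bar\alpha\cdot\delta_0[t_1^{pN}]$ equals $\pm\alpha_1\beta_N$, and it is non-zero.
\end{prop}

\begin{proof}
Modulo $p$, we have $\bar\alpha\equiv v_1^{N-1}[t_1]$ and
\[
d(v_2^{p^i})=v_1^{p^i}[t_1^{p^{i+1}}]-v_1^{p^{i+1}}[t_1^{p^i}].
\]
These relations show that $v_1^{pN-1}[t_1^N]$ is cohomologous to a multiple of $[t_1]$, whose square is zero. Therefore $\bar\alpha\cdot[t_1^{pN}]=\pm\delta_1(v_2^N[t_1]/v_1)$. So our product is $\pm\delta_0\delta_1z=\pm\alpha_1\beta_N$, where
\[
z=v_2^N[t_1]/pv_1\in H^1(BP_*/(p^\infty,v_1^\infty))
\]
has weight $(p+1)N$.

The class $v_2^N[t_1]$ is non-zero in $H^1(BP_*/I_2)$. Indeed, coboundaries vanish on automorphisms, while this cocycle does not vanish on the automorphism $x+_Fx^p$ of the height $2$ Honda law. The kernel of division by $v_1$ comes from $H^0(BP_*/(p,v_1^\infty))$ in weight $(p+1)N+1$. The kernel of division by $p$ comes from $H^0(BP_*/(p^\infty,v_1^\infty))$ in weight $(p+1)N$. Both groups vanish by Lemma~\ref{lem:H0}, so $z\neq0$.

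Finally, $H^1(v_1^{-1}BP_*/p^\infty)$ and $H^*(BP_*\otimes\Q)$ vanish in non-zero weights \cite{MRW}. So $\delta_0\delta_1z\neq0$.
\end{proof}

\section{The kernel of the unit map}\label{sec:kernel}

\subsection{Elements of the kernel}

\begin{proof}[Proof of Theorem~\ref{thm:elements} for $p=2$]
Set $N=2^{j-2}$. The element $\eta_j$ has Adams--Novikov filtration $2$, and the Thom reduction of its representative $\bar\eta$ is $h_1h_j$. The map from $H^2(P;\F_2)$ to the Adams $2$-line takes $[t_1^{2^a}|t_1^{2^b}]$ to $h_{a+1}h_{b+1}$. It is injective by Adams's description of the $2$-line. So we may choose $\bar\eta$ with leading term $[t_1|t_1^{2N}]$.

Proposition~\ref{prop:two} with $w=4i$ shows that $\eta_j\rho_{8i-1}$ has filtration exactly $3$. Non-zero elements of the image of $J$ in this stem have filtration $1$. The product dies in $\MO{8i}$ because $\rho_{8i-1}$ does.
\end{proof}

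Now let $p$ be odd, and set $q=2p-2$, $N=p^j$, and $n=Nq$. Let $X$ be the Thom spectrum of the loop map $\Omega S^{q+1}\to BU$ that extends a suitable generator of $\pi_qBU$. Then $BP_*X=BP_*[y]$, with coaction $y\mapsto1\otimes y+t_1\otimes1$. Let $X_m$ be the $mq$-skeleton.

\begin{lem}\label{lem:b}
There is an element $b\in\pi_{pn-2}X_{N-1}$ that is detected by a unit multiple of $\delta_0[t_1^{pN}]$ on the bottom cell.
\end{lem}

\begin{proof}
The Thom diagonal and the James splitting give a map
\[
X\to X\wedge\Omega S^{q+1}_+\to\Sigma^nX
\]
that takes $y^i$ to $\binom iNy^{i-N}$. Since $\binom iN$ is a unit for $N\leq i<pN$, we obtain a cofiber sequence
\[
X_{N-1}\to X_{pN-1}\to\Sigma^nX_{(p-1)N-1}
\]
that is short exact in $BP$-homology. Let $b$ be the boundary of the attaching map of the cell $y^{(p-1)N}$. By the geometric boundary theorem, $b$ is detected by the connecting homomorphism applied to $d(y^{(p-1)N})$.

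Let $u=\binom{pN}N$, so $\ord u=1$. The cocycle $d(y^{(p-1)N})$ lifts to
\[
\frac1u\sum_{N\leq i<pN}\binom{pN}i[t_1^{pN-i}]y^i
=\frac1u\,d(y^{pN})-\frac1u[t_1^{pN}]-\sum_{0<i<N}\frac1u\binom{pN}i[t_1^{pN-i}]y^i.
\]
The last sum is an integral cochain for $X_{N-1}$. So the coboundary of the lift is cohomologous to $-u^{-1}d[t_1^{pN}]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elements} for odd $p$]
The unit of $ko$ extends over $X_{N-1}$, since the cells lie in dimensions divisible by $4$. The counit
\[
\Sigma^\infty O\langle n-1\rangle\to\Sigma^{-1}\tau_{\geq n}ko\simeq\Sigma^{n-1}ko
\]
is $(2n-2)$-connected, and $\Sigma^{n-1}X_{N-1}$ has dimension $2n-1-q$. So the extension lifts to $\Sigma^\infty O\langle n-1\rangle$. Composing with $J$, we obtain a map $g\colon\Sigma^{n-1}X_{N-1}\to S$ that is null in $\MO{n}$. On the bottom cell, $g$ generates the image of $J$.

The map $g$ is zero in $BP$-homology. By the geometric boundary theorem and Lemma~\ref{lem:b}, the composite $g\circ\Sigma^{n-1}b$ is detected by a unit multiple of $\bar\alpha\cdot\delta_0[t_1^{pN}]$. Now apply Proposition~\ref{prop:odd}. The composite has filtration $3$, so it is not in the image of $J$.
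\end{proof}

\begin{proof}[Proof of parts (1) and (2) of Theorem~\ref{thm:main}]
Part (2) is the second row of Theorem~\ref{thm:elements}. For $n=2^j-8$, use $\eta_{j+1}\rho_{n-1}$. For general $n$, let $n'=8\lceil n/8\rceil$, and let $j$ be least such that $2^{j-1}>n'$. Then $\eta_j\rho_{n'-1}$ lies in a stem at most $5n'-1\leq5n+34$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifolds}]
The stem of $\eta_{j+1}\rho_{n-1}$ is odd, so this element is represented by a framed homotopy sphere \cite{KM}. The sphere does not bound a parallelizable manifold, because the element is not in the image of $J$. It does bound a manifold with a $\BO{n}$-structure, and surgery below the middle dimension makes that manifold $(n-1)$-connected.
\end{proof}

\subsection{The lower bound}

The next lemma is essentially due to Stolz \cite{Stolz}.

\begin{lem}\label{lem:stolz}
Every element in the kernel of $\pi_kS\to\pi_k\MO{n}$ has Adams filtration at least $\frac n{2p-2}-O(\log k)$.
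\end{lem}

\begin{proof}
If $p$ is odd, let $m'=m+2p-2$. If $p=2$, let $m$ and $m'$ be consecutive degrees of non-zero homotopy groups of $BO$. We use the calculations of $H^*(\BO{m};\F_p)$ by Stong, Singer, and Giambalvo \cite{Sto,Sin,Gia}. They show that $\BO{m'}\to\BO{m}$ is zero in reduced homology through degree $k+1$, once $m$ exceeds a constant multiple of $\log k$. The same is then true of $\MO{m'}/S\to\MO{m}/S$.

An element of the kernel is the boundary of a map $S^{k+1}\to\MO{n}/S$. Passing to minimal $(k+1)$-skeleta, we see that it factors through $\frac n{2p-2}-O(\log k)$ maps that are zero in homology.
\end{proof}

\begin{proof}[Proof of part (3) of Theorem~\ref{thm:main}]
Let $x$ be an element of the kernel in stem $k\leq(p+1)n$ that is not in the image of $J$. Then $k\geq n-1$. The group $\pi_kL_{K(1)}S$ is accounted for by the image of $J$ and the $\mu$-family. The $\mu$-family is detected by $ko$, and the unit of $ko$ factors through $\MO{n}$. After subtracting an element of the image of $J$, we may therefore assume that $x$ is $K(1)$-locally trivial. It is still a non-zero element of the kernel.

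The Adams filtration of $x$ is at most $\frac k{2p^2-2}+O(1)$. For $p=2$, this is Theorem~\ref{thm:line}. For odd $p$, it is Burklund's theorem \cite[Proposition 6.3.20]{cook}; see also \cite[Section 1]{BHS2}. Lemma~\ref{lem:stolz} now gives $k\geq(p+1)n-O(\log n)$.

For the integral statement, we also use that $\kappa_p(n)\geq3n-3$ for all odd $p$ and all $n>232$. This is \cite[Theorem 3.2]{BHS2} together with \cite[Theorem 1.1]{BHS1}.
\end{proof}

\begin{rem}
The rest of the manuscript is devoted to Theorem~\ref{thm:line}. It is independent of Sections~\ref{sec:products} and~\ref{sec:kernel}, and it is used only in the preceding proof.
\end{rem}

\section{The $v_1$-periodic cobar complex}\label{sec:algebra}

From now on, $p=2$. Let $\widetilde\Omega$ be the Rees construction of $\Omega(BP_*)$ for the $I$-adic filtration. It is defined over
\[
\Z_{(2)}[\lambda,q_0,q_1,\ldots]/(\lambda q_0-2),\qquad v_i=\lambda q_i,
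\]
where $\lambda$ has weight $0$ and Chow degree $-1$. The \emph{depth} of an element is its weight minus its Chow degree. Fix a weight $w>0$, and write $e=\ord w$. The goal of this section is the following result.

\begin{prop}\label{prop:torsion}
The group $H^s\bigl(q_1^{-1}\widetilde\Omega/(q_0^\infty,\lambda^\infty)\bigr)$ in weight $w$ and depth $d$ is annihilated by $\lambda^2$ if $d\geq\max(w/2,s)+16$.
\end{prop}

\subsection{A smaller complex}

Let $R=\Z_{(2)}[\lambda,q_0]/(\lambda q_0-2)$, graded by depth. Let $\mathcal C\subset\Q[\chi]$ be the ring of polynomials that take $2$-integral values at odd integers, with $\Delta\chi=\chi\otimes\chi$. Define a graded ring $A$ by
\[
A_d=\lambda^d\cdot\{f\in\mathcal C:2^df\in\Z_{(2)}[\chi]\}.
\]
For $y$ of depth $|y|\geq0$, write $\theta(y)=(y^2-\lambda^{|y|}y)/q_0$. Set $x_1=(\chi-1)/q_0$ and $x_{i+1}=\theta(x_i)$, so $x_i$ has depth $2^i-1$.

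Consider the squarefree monomial in the $x_i$ of degree $m$ in $\chi$. It equals $\lambda^af$, where $a=m+\ord(m!)$, $f\in\mathcal C$, and $2^af$ is a monic integral polynomial. These $f$ have the same leading coefficients as the binomial basis of $\mathcal C$, up to units. So the squarefree monomials form an $R$-basis of $A$. In particular, $A$ and $A\otimes_RA$ are closed under $\theta$, so $A$ is a bialgebra.

\begin{lem}\label{lem:model}
In weight $w$, the complex $q_1^{-1}\widetilde\Omega/(q_0^\infty,\lambda^\infty)$ is quasi-isomorphic to $K/\lambda^\infty$, where $K$ is the cobar complex of $A$ with coefficients in $\chi^w\cdot R/q_0^\infty$.
\end{lem}

\begin{proof}
Send the Hazewinkel generators $v_i$ to zero for $i\geq2$, and send $\eta_R(v_1)$ to $\chi v_1$. Then $t_n$ maps to $v_1^{2^n-1}g_n$, where $g_0=1$ and
\[
\chi^{2^n-1}=\sum_{i=0}^n2^ig_i^{2^{n-i}}.
\]
Dwork's lemma shows that $g_n\in\mathcal C$. By induction, $G_n=2^{2^n-1}g_n$ is an integral polynomial, with $G_1=\chi-1$ and $G_n\equiv G_{n-1}^2$ modulo $2$. So $\lambda^{2^n-1}g_n$ lies in $A$ and is congruent to $x_n$ modulo $\lambda$.

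We obtain a map of cobar complexes. Modulo $(q_0,\lambda)$, it is the change-of-rings map along $P\to P/(t_1^2,t_2^2,\ldots)$ with coefficients in $q_1^{-1}Q/q_0$. This is a quasi-isomorphism by Lemma~\ref{lem:coinduced}. The sequence $(q_0,\lambda)$ is regular on both sides, so the five lemma and a passage to colimits finish the proof.
\end{proof}

The cohomology of $A/(q_0,\lambda)$ is $\F_2[z_1,z_2,\ldots]$, where $z_i=[x_i]$. Write $\partial$ for the $\lambda$-Bockstein.

\begin{lem}\label{lem:bockstein}
On $\F_2[z_1,z_2,\ldots]$, the derivation $\partial$ satisfies $\partial z_1=\partial z_2=0$ and $\partial z_{i+1}=z_i^2$ for $i\geq2$.
\end{lem}

\begin{proof}
Let $\epsilon_i$ be the reduced coproduct of $x_i$, so $\epsilon_1=q_0\,x_1\otimes x_1$. We have
\[
\theta(a+b)=\theta(a)+\theta(b)+\lambda ab,\quad
\theta(\lambda a)=\lambda^2\theta(a),\quad
\theta(q_0a)=q_0a^2-\lambda^{|a|-1}a.
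\]
Therefore
\[
\epsilon_{i+1}=\lambda\,x_i\otimes x_i+\lambda(x_i\otimes1+1\otimes x_i)\epsilon_i+\theta(\epsilon_i).
\]
This gives $\epsilon_2\equiv0$ modulo $q_0$. If $i\geq2$ and $\epsilon_i\in(q_0,\lambda)$, then it gives $\epsilon_{i+1}\equiv\lambda\,x_i\otimes x_i$ modulo $(q_0,\lambda^2)$.
\end{proof}

\subsection{The towers}

The complex $K$ is $\lambda$-torsion free. Its parts of depth $d$ form an increasing filtration $K_d$ of a complex $K_\infty$, and $K/\lambda^\infty$ in depth $d$ is $K_\infty/K_d$. The spectral sequence of this filtration has $E_1=H^*(K/\lambda)$ and $d_1=\partial$. The differential $d_r$ lowers depth by $r$.

\begin{lem}\label{lem:towers}
In cohomological degree $s$ and depths greater than $s+3$, the $E_2$-page is a subquotient of the span of:
\begin{enumerate}
\item one class of degree $0$ in each depth up to $2^{e+1}-1$.
\item one class of degree $1$ in each depth from $2^i$ to $2^{i+1}-2$, for $2\leq i\leq e$.
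\end{enumerate}
The classes in (1) form a basis of $E_1$ in degree $0$. In degree $1$ and depths greater than $4$, the dimension of $\ker\partial$ is at most the number of classes in (2).
\end{lem}

\begin{proof}
Modulo $\lambda$, we have $\chi^{2^{i-1}}=1+q_0^{2^i-1}x_i$. So $A/\lambda$ is the tensor product of the subcoalgebras spanned by $1$ and $x_i$. Write $w=\sum w_i2^{i-1}$ in binary. Then $K/\lambda$ is equivalent to $\F_2[q_0]/q_0^\infty\otimes\F_2[z_1,z_2,\ldots]$, with
\[
d(z^m)=\sum_i(m_i+w_i)\,q_0^{2^i-1}z_iz^m.
\]
For a monomial $z^m$, let $i$ be the least index such that $m_i$ or $w_i$ is non-zero. Pair $z^m$ with $z_iz^m$ whenever $m_i+w_i$ is odd. Every monomial belongs to exactly one pair, and the complex splits accordingly into two-term complexes. Thus $E_1$ is the sum of the spaces $V_i/q_0^l$ for $1\leq l\leq2^i-1$, where
\[
V_i=z_i\,\F_2[z_i^2,z_{i+1},\ldots]\quad(i\leq e),\qquad
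V_{e+1}=\F_2[z_{e+1}^2,z_{e+2},\ldots].
\]
The second members of the pairs become zero in $E_1$ upon division by $q_0$.

Filter $E_1$ by the kernels of the powers of $q_0$. Multiplication by $q_0^{l-1}$ embeds the $l$th quotient in $\ker q_0$, where Lemma~\ref{lem:bockstein} computes $\partial$. On $V_i$, the terms that arise from $\partial z_i=z_{i-1}^2$ are second members of pairs, so they vanish. What remains is the Koszul differential $z_{a+1}\mapsto z_a^2$ for $a\geq\max(i,2)$.

For $2\leq i\leq e$, the homology of $V_i$ is spanned by $z_i$. For $i=e+1\geq2$, it is spanned by $1$. For $i=1$, it is spanned by monomials $z_1^a$ and $z_1^az_2$, which contribute in depths at most $s+3$. The last claim follows because this graded differential is zero in degree $0$.
\end{proof}

\begin{lem}\label{lem:E3}
The $E_3$-page is zero in degree $s$ and depths at least $\max(w/2,s)+16$.
\end{lem}

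\begin{proof}
If $e\leq3$, this follows from Lemma~\ref{lem:towers}. Assume that $e\geq4$, and set $d_0=2^{e-1}\leq w/2$ and $r=2^{e-3}$. Consider the functional on $\Q[\chi]$ given by
\[
\mu(\chi^m)=(1+(-1)^m)\prod_{i=0}^{r-1}(5^m-25^i).
\]
It is an integral combination of evaluations at odd integers, so $\mu(\mathcal C)\subset\Z_{(2)}$. It vanishes on $1$ and on odd powers of $\chi$, and
\[
\ord\mu(\chi^{2m})=1+3r+\ord(r!)+\ord\binom mr=d_0+\ord\binom mr.
\]
In particular, $\mu(\Z_{(2)}[\chi])\subset2^{d_0}\Z_{(2)}$ and $\ord\mu(\chi^w-1)=d_0+2$.

The class of degree $0$ and depth $l$ is represented by odd multiples of $2^{-l}\in\Q/\Z_{(2)}$. Its coboundary lies in $K_d$ only if
\[
\chi^w-1\in2^l\mathcal C+2^{l-d}\Z_{(2)}[\chi].
\]
If $d\geq d_0$, then applying $\mu$ shows that $l-d\leq2$. So each class of degree $0$ with depth $l\geq d_0+3$ supports a non-zero $d_1$ or $d_2$, whose target has depth greater than $d_0$.

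There are $2^{e+1}-3-d_0$ such classes. This is exactly the number of classes in part (2) of Lemma~\ref{lem:towers} with depth greater than $d_0$. So all $\partial$-cycles of degree $1$ in those depths are hit.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torsion}]
Represent a class in $H^s(K_\infty/K_d)$ by $y\in K_l$ with $dy\in K_d$. If $l\geq d+3$, then $y$ defines a class on the $E_3$-page. This class is zero by Lemma~\ref{lem:E3}, so we may change $y$ by a coboundary to lower $l$. Eventually $y\in K_{d+2}$, which means that $\lambda^2$ annihilates the class.
\end{proof}

\section{The line of slope $\frac16$}\label{sec:line}

The proof exchanges Adams filtration for Adams--Novikov filtration. Proposition~\ref{prop:torsion} makes this exchange at a fixed rate, and the nilpotence theorem converts Adams--Novikov filtration into connectivity at a better rate.

\subsection{Synthetic spectra}

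We work in $2$-local $H\F_2$-synthetic spectra \cite{Pst}, \cite[Section 9]{BHS1}. They are generated by the bigraded spheres \cite{Law}. We grade homotopy groups by stem and Adams filtration $(k,f)$. So $\lambda$ has degree $(0,-1)$, and suspension has degree $(1,-1)$. We use these standard facts.
\begin{itemize}
\item The functor $\nu$ from spectra is symmetric monoidal. It preserves sums, and it preserves cofiber sequences that are short exact in homology. Inverting $\lambda$ recovers the underlying spectrum.
\item A map of Adams filtration at least $f$ lifts to a synthetic map of filtration $f$.
\item The ring $\pi_{*,*}\nu BP$ is the Rees ring of $BP_*$.
\end{itemize}

Let $\bS=\nu S$, and let $q_0\in\pi_{0,1}\bS$ lift $2$. The Adams self-map of $S/2$ has Adams filtration $4$ \cite{DM81}. So it lifts to a self-map of $\bS/q_0$, which induces multiplication by $q_1^4$ after tensoring with $\nu BP$. Let $L$ be the finite localization of $\bS$ away from the cofiber of this self-map. Then $L\otimes-$ inverts $q_1$ on $\nu BP\otimes\bS/q_0$, and hence on each $\nu BP\otimes\bS/q_0^a$. By the height one telescope conjecture \cite{Mah82}, $L[\lambda^{-1}]=L_1S$.

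Let $U=\Sigma^{-1}\bS/q_0^\infty$. Define $C$, $B$, and $W$ as the fibers of
\[
U\to L\otimes U,\qquad U\to(L\otimes U)[\lambda^{-1}],\qquad L\otimes U\to(L\otimes U)[\lambda^{-1}].
\]
There is a cofiber sequence $C\to B\to W$, and there is a map $B\to\bS$.

\begin{lem}\label{lem:vanish}
The group $\pi_{k,f}(\nu BP\otimes C)$ is zero if $f\geq\frac k6+1$.
\end{lem}

\begin{proof}
These groups are the double desuspension of $\pi_{*,*}\nu BP/(q_0^\infty,q_1^\infty)$. Multiplication by $\lambda$, or by $q_i$ for $i\geq2$, does not increase $f-\frac k6$. Division by $q_0$ or $q_1$ decreases it. So the largest value occurs on $\Sigma^{-2}(q_0q_1)^{-1}$, which has degree $(-4,0)$.
\end{proof}

\subsection{Exchanging filtrations}

Let $\BPb$ be the fiber of $S\to BP$. The fiber of $\bS\to\nu BP$ is $T=\Sigma^{0,1}\nu\BPb$. We write $T^s$ for its tensor powers.

\begin{lem}\label{lem:trade}
Let $k>0$ and $f\leq\frac k4-14$, and let $y\in\pi_{k,f}W$. There are elements $y_s\in\pi_{k,f-2s-2}(T^s\otimes W)$ such that $y_0=\lambda^2y$ and $y_{s+1}$ maps to $\lambda^2y_s$.
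\end{lem}

\begin{proof}
The $E_1$-page of the tower $T^s\otimes W$ is $q_1^{-1}\widetilde\Omega/(q_0^\infty,\lambda^\infty)$. The group $\pi_{k,f'}(\nu BP\otimes T^s\otimes W)$ has weight $\frac12(k+s+2)$ and Chow degree $f'-s-2$. For $f'\leq f$, Proposition~\ref{prop:torsion} shows that $\lambda^2$ annihilates the $E_2$-page in this degree.

Start with $y_0'=y$. Given $y_s'\in\pi_{k,f-2s}(T^s\otimes W)$, the image of $\lambda^2y_s'$ on the $E_1$-page is a boundary. So there is an element $y_{s+1}'$ that agrees with $\lambda^2y_s'$ in $T^{\max(s-1,0)}\otimes W$. Let $y_s$ be the image of $y_{s+1}'$.
\end{proof}

We use the following form of the nilpotence theorem, due to Hopkins and Smith; see \cite{Mat} and \cite[Appendix B]{BHS1}. There is a function $\phi(k)=o(k)$ such that, for every connective spectrum $Y$, all elements of $\pi_{\leq k}Y$ with Adams--Novikov filtration at least $\phi(k)$ are zero.

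Choose $m\geq1$ with $\phi(18m)\leq m$. Apply the theorem to the $18m$-fold suspension of the dual of the $18m$-skeleton of $\BPb^{\wedge m}$. We conclude that $\BPb^{\wedge m}\to S$ factors through the quotient $D$ by this skeleton. The spectrum $D$ is $18m$-connective, and its cells all have the same parity. Write $D^j$ for $\nu(D^{\wedge j})$. The projection gives a map $\pi\colon\Sigma^{0,-m}T^m\to D^1$.

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Let $f=\lceil k/6\rceil+3m+2$. We may assume that $k$ is so large that $f\leq\frac k4-14$, since finitely many stems can be absorbed into the constant. Let $x\in\pi_kS$ be $K(1)$-locally trivial and of Adams filtration at least $f$. We will show that $x=0$.

Lift $x$ to $\pi_{k,f}\bS$. The lift is $q_0$-power torsion by Adams's vanishing line, so it lifts to $U$. The homotopy of $(L\otimes U)[\lambda^{-1}]$ in stem $k>0$ injects into $\pi_kL_{K(1)}S$. So $x$ lifts further to an element $u\in\pi_{k,f}B$. Apply Lemma~\ref{lem:trade} to the image $y$ of $u$ in $W$.

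Set $f_j=f-2-3mj$. We inductively construct elements
\[
u_j\in\pi_{k,f_j}(D^j\otimes B)
\]
with two properties. First, $u_j$ maps to $\pi^{\otimes j}(y_{mj})$ in $D^j\otimes W$. Second, after inverting $\lambda$, the element $u_j$ maps to $x$ in $\pi_kS$. We begin with $u_0=\lambda^2u$.

Given $u_j$, consider the square
\[
\begin{array}{ccc}
D^j\otimes T^m\otimes B&\longrightarrow&D^j\otimes B\\
\downarrow&&\downarrow\\
D^j\otimes T^m\otimes W&\longrightarrow&D^j\otimes W.
\end{array}
\]
The elements $\lambda^{2m}u_j$ and $(\pi^{\otimes j}\otimes1)(y_{mj+m})$ have degree $(k,f_j-2m)$, and they agree in the lower right corner. The obstruction to a common lift to the upper left corner lies in
\[
\pi_{k,f_j-2m}\bigl(D^j\otimes(\bS/T^m)\otimes C\bigr).
\]
The object $D^j\otimes\bS/T^m$ has a finite filtration whose quotients are sums of objects $\Sigma^{a,s}\nu BP$, with $a\geq18mj$ and $s\leq m-1$. For these values,
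\[
f_j-2m-s\geq\frac k6-3mj+1\geq\frac{k-a}6+1.
\]
So the obstruction group is zero by Lemma~\ref{lem:vanish}. Apply $\pi$ to a common lift to obtain $u_{j+1}$. It has both required properties.

It follows that $x$ factors through $D^{\wedge j}$ for every $j$. This spectrum is $18mj$-connective, so $x=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} M. Andrews, \emph{The $v_1$-periodic part of the Adams spectral sequence at an odd prime}, Ph.D. thesis, MIT, 2015.

\bibitem{Bur} R. Burklund, \emph{How big are the stable homotopy groups of spheres?}, arXiv:2203.00670.

\bibitem{cook} R. Burklund, \emph{Synthetic cookware}, as cited in \cite{BHS2}.

\bibitem{BHS1} R. Burklund, J. Hahn, and A. Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023); arXiv:1910.14116.

\bibitem{BHS2} R. Burklund, J. Hahn, and A. Senger, \emph{Inertia groups in the metastable range}, arXiv:2010.09869.

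\bibitem{BX} R. Burklund and Z. Xu, \emph{The Adams differentials on the classes $h_j^3$}, arXiv:2302.11869.

\bibitem{DM81} D. M. Davis and M. Mahowald, \emph{$v_1$- and $v_2$-periodicity in stable homotopy theory}, Amer. J. Math. 103 (1981).

\bibitem{DM89} D. M. Davis and M. Mahowald, \emph{The image of the stable $J$-homomorphism}, Topology 28 (1989).

\bibitem{DHS} E. S. Devinatz, M. J. Hopkins, and J. H. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988).

\bibitem{Gia} V. Giambalvo, \emph{The mod $p$ cohomology of $BO\langle4k\rangle$}, Proc. Amer. Math. Soc. 20 (1969).

\bibitem{IKLRZ} D. Isaksen, H. J. Kong, G. Li, Y. Ruan, and H. Zhu, \emph{Exotic periodic phenomena in the cohomology of the moduli stack of $1$-dimensional formal group laws}, arXiv:2504.14383.

\bibitem{IWX} D. Isaksen, G. Wang, and Z. Xu, \emph{Stable homotopy groups of spheres: from dimension 0 to 90}, arXiv:2001.04511.

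\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).

\bibitem{Law} T. Lawson, \emph{Synthetic spectra are (usually) cellular}, preprint, 2024.

\bibitem{Mah77} M. Mahowald, \emph{A new infinite family in ${}_2\pi_*^s$}, Topology 16 (1977).

\bibitem{Mah82} M. Mahowald, \emph{The image of $J$ in the $EHP$ sequence}, Ann. of Math. 116 (1982).

\bibitem{Mat} A. Mathew, \emph{Examples of descent up to nilpotence}, arXiv:1701.01528.

\bibitem{Mil} H. R. Miller, \emph{On relations between Adams spectral sequences, with an application to the stable homotopy of a Moore space}, J. Pure Appl. Algebra 20 (1981).

\bibitem{MRW} H. R. Miller, D. C. Ravenel, and W. S. Wilson, \emph{Periodic phenomena in the Adams--Novikov spectral sequence}, Ann. of Math. 106 (1977).

\bibitem{Pst} P. Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023).

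\bibitem{Rav} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem{Sin} W. M. Singer, \emph{Connective fiberings over $BU$ and $U$}, Topology 7 (1968).

\bibitem{Stolz} S. Stolz, \emph{Hochzusammenh\"angende Mannigfaltigkeiten und ihre R\"ander}, Lecture Notes in Math. 1116, Springer, 1985.

\bibitem{Sto} R. E. Stong, \emph{Determination of $H^*(BO(k,\ldots,\infty),Z_2)$ and $H^*(BU(k,\ldots,\infty),Z_2)$}, Trans. Amer. Math. Soc. 107 (1963).

\end{thebibliography}

\end{document}
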